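# Hives are action variables: bending flows for sums of arbitrary Hermitian matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flaschka and Millson constructed action variables on symplectic quotients of products of projective spaces. They asked for explicit action variables on quotients of products of flag manifolds, with a momentum polytope whose lattice points count tensor product multiplicities. We construct them for all coadjoint orbits of $U(n)$, with no assumption of rationality, genericity or smoothness. They are growth exponents of the monodromy of a Fuchsian system, and the polytope is the Knutson–Tao hive polytope. In particular, we obtain a canonical, continuous, measure-preserving map from Hermitian triples to hives.

## 1. Introduction

Let $\boldsymbol\lambda=(\lambda^1,\dots,\lambda^N)$, $N\ge3$, be weakly decreasing real $n$-tuples, and put
$$M_{\boldsymbol\lambda}=\{(A_1,\dots,A_N):\ A_r\text{ Hermitian with spectrum }\lambda^r,\ \textstyle\sum A_r=0\}/U(n).$$
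This is a stratified symplectic space with a connected open dense stratum $M^\circ_{\boldsymbol\lambda}$ [SL]. We normalize the form on each orbit so that a function $F$ generates the flow $\dot A=[\mathrm i\nabla F,A]$. The *diagonals* of the polygon are $S_r=A_1+\dots+A_r$.

Flaschka and Millson [FM] treat the case where each $A_r$ is a rank one matrix plus a scalar. The eigenvalues of the diagonals are then a complete set of action variables on a dense open set, and their image is a Gelfand–Tsetlin polytope. In general the triangles $(S_{r-1},A_r,-S_r)$ have moduli of their own. Finding explicit action variables for them, and computing the polytope, is the problem posed in the introduction of [FM].

### Previous results

* Knutson and Tao [KT1, KT2] proved that integral hives count tensor product multiplicities, and that real hives solve Horn's problem and compute the symplectic volume for $N=3$. They asked for a direct correspondence behind this equality of volumes. Other proofs of the hive criterion are given in [Sp, APS, MPW].
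* For rational weights, the toric degenerations of Manon [Ma] and the theorem of Harada and Kaveh [HK] give integrable systems with polytopal image. The Hamiltonians are limits of gradient-Hamiltonian flows and depend on auxiliary choices. Hoffman and Lane [HL] reach irrational weights for single orbits and multiplicity-free spaces.
* The case $n=N=3$ is studied through spectral curves in [HJRSW]. The preprint [We] proposes a torus action for three generic orbits, with a Gelfand–Tsetlin polytope as image rather than a hive polytope.
* Danilov and Koshevoy [DK] proposed an explicit map from Hermitian pairs to hives, but it is only conjectured to satisfy the hive inequalities (see [Lo]). A conjecture relating WKB exponents of Stokes matrices to periods and rhombus inequalities is made in [ANXZ]. A conditional map from triples of non-archimedean norms to honeycombs is described in [HKKP, §7.3].

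### The new results

Let $T_n=\{(i,j,k)\in\mathbb Z_{\ge0}^3:i+j+k=n\}$. A *hive* is a function $h:T_n\to\mathbb R$ with $h_{n00}=0$ that satisfies the rhombus inequalities
$$h_{ijk}+h_{i-2,j+1,k+1}\le h_{i-1,j+1,k}+h_{i-1,j,k+1}$$
and their cyclic permutations. Equivalently, its piecewise linear extension over the standard triangulation is concave. Its *type* $(\lambda,\mu,\nu)$ consists of the successive differences of $h_{n-j,j,0}$, of $h_{0,n-k,k}$, and of $h_{n-k,0,k}$.

For a pair $\Psi=(A,B)$ of Hermitian matrices, solve
$$g'(z)=\frac{\mathrm i}{\pi}\Phi(z)g(z),\qquad \Phi(z)=\frac Az+\frac B{z-1},\qquad g(-1)=I \tag{1}$$
in the upper half-plane $\mathbb H$. The matrix $g^*g$ is constant on each of $I_1=(-\infty,0)$, $I_2=(0,1)$, $I_3=(1,\infty)$. Call its values $H_1=I,H_2,H_3$, and write
$$\det(x_1H_1+x_2H_2+x_3H_3)=\sum D_{ijk}(\Psi)\,x_1^ix_2^jx_3^k .$$
Define, with $\Psi'$ running over Hermitian pairs,
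$$\boxed{\ \mathbf h_{ijk}(\Psi)=\limsup_{t\to\infty,\ \Psi'\to\Psi}\ \frac1{2t}\log D_{ijk}(t\Psi').\ }\tag{2}$$
Let $\sigma(A,B)$ be the vector of coefficients of $\det(w-xA-yB)$, and let $\mathcal B$ be the set of its values on Hermitian pairs.

**Theorem A.** *$\mathbf h(A,B)$ is a hive whose type consists of the spectra of $A$, $B$ and $A+B$. It depends only on $\sigma(A,B)$, and the induced map from $\mathcal B$ to the cone of hives is a homeomorphism.*

Let $P_{\boldsymbol\lambda}$ be the polytope of tuples of hives $(h^2,\dots,h^{N-1})$ in which $h^r$ has type $(\kappa^{r-1},\lambda^r,\kappa^r)$. Here $\kappa^1=\lambda^1$, $\kappa^{N-1}=(-\lambda^N_n,\dots,-\lambda^N_1)$, and the other $\kappa^r$ are free. By [KT1, KT2], it is nonempty exactly when $M_{\boldsymbol\lambda}$ is. For integral $\boldsymbol\lambda$, its number of lattice points is $\dim(V_{\lambda^1}\otimes\dots\otimes V_{\lambda^N})^{U(n)}$. We normalize Lebesgue measure $\operatorname{vol}$ on $P_{\boldsymbol\lambda}$ by the lattice $\Lambda$ of integer vectors parallel to it.

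**Theorem B.** *Let $M_{\boldsymbol\lambda}$ be nonempty, of dimension $2d$, and put $\mathbf H=(\mathbf h(S_{r-1},A_r))_{2\le r\le N-1}$.*

1. *$\mathbf H$ maps $M_{\boldsymbol\lambda}$ continuously onto $P_{\boldsymbol\lambda}$, and $\dim P_{\boldsymbol\lambda}=d$.*
2. *$\mathbf H$ pushes the Liouville measure of $M^\circ_{\boldsymbol\lambda}$ forward to $(2\pi)^d\operatorname{vol}$.*
3. *There is a dense open $P'\subset P_{\boldsymbol\lambda}$ whose preimage is dense and open in $M^\circ_{\boldsymbol\lambda}$. On this preimage, $\mathbf H$ is smooth and is the momentum map of a free action of a $d$-torus whose orbits are the fibres. In particular, the entries of $\mathbf H$ Poisson commute and generate $2\pi$-periodic flows there.*
4. *Locally over $P'$, each entry of $\mathbf H$ is a constant plus an integer combination of abelian integrals $\frac1\pi\operatorname{Im}\int y\,dz$ on the spectral curves $\det(y-\Phi(z))=0$ of the triangles.*

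In the rank one case each hive is a linear function of its type, by Pieri's rule, so $\mathbf H$ reduces to the bending Hamiltonians of [FM]. We do not describe the complement of $P'$ or give global angle variables.

**Plan.** We construct the inverse $\beta$ of the map in Theorem A. In §4 we show that the periods of the curve $\beta(h)$ are integer combinations of the entries of $h$. In §5 we show that $\beta$ is Hölder, and in §6 we deduce that it is injective. Actions are periods (§7), so $\beta$ cannot decrease volume. Comparing total volumes finishes the proof (§8).

The link between the coefficients $D_{ijk}$ and hives is due to Speyer [Sp]. The use of monodromy to pass from sums to products of matrices goes back to Hitchin and Boalch (see [Bo]).

## 2. The differential equation

For a complex pair $\Psi$, let $g_\pm$ be the continuations of the solution of (1) through the upper and lower half-planes, and put $H_r=g_-^{-1}g_+$ on $I_r$. For Hermitian pairs $g_-(z)^{-1}=g_+(\bar z)^*$, so this agrees with the earlier definition. The matrices $H_2,H_3$ are the monodromies along free generators of the fundamental group. By Gronwall's inequality, they and their inverses are entire functions of $\Psi$ of exponential type.

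If $A$ has eigenvalues $\lambda_l$, put
$$J(A)=\prod_{l<m}\frac{\sinh(\lambda_l-\lambda_m)}{\lambda_l-\lambda_m}.$$

**Lemma 1.** *(a) For Hermitian $\Psi$, the matrices $H_2,\ H_2^{-1}H_3,\ H_3$ are similar to $e^{2A},\ e^{2B},\ e^{2(A+B)}$, and $\|g^{\pm1}\|\le e^{\|A\|+\|B\|}$ on $\mathbb H$.*

*(b) The map $\Psi\mapsto(H_2,H_3)$ is a diffeomorphism from Hermitian pairs onto positive definite pairs. It pulls the $GL_n(\mathbb C)^2$-invariant measure back to a constant multiple of $J(A)J(B)J(A+B)\,dA\,dB$.*

*Proof.* (a) The exponents are imaginary, hence nonresonant. So near $0$ we have $g=u(z)z^{\mathrm iA/\pi}c$, with $u$ holomorphic, $u(0)=I$ and $c$ constant. Thus $H_1=c^*e^{-2A}c$ and $H_2=c^*c$, and $g^{\pm1}$ is bounded in $\mathbb H$ near $0$. The points $1$ and $\infty$ are treated in the same way. The bound follows from the maximum principle.

(b) Let $\mathcal J$ be the Jacobian of the complex map with respect to the holomorphic Haar form. It is entire of exponential type. Put $\mathcal J_0=J(A)J(B)J(A+B)$.

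If a variation $\delta\Psi$ fixes the monodromy, then $X=\delta g\,g^{-1}$ is single-valued of moderate growth, hence rational. It satisfies $X'=\frac{\mathrm i}\pi([\Phi,X]+\delta\Phi)$ and $X(-1)=0$. A pole of $X$ forces two eigenvalues of $A$, $B$ or $A+B$ to differ by a nonzero multiple of $\pi \mathrm i$, which means $\mathcal J_0=0$. Otherwise $X=0$ and $\delta\Psi=0$. So $\mathcal J$ vanishes only where $\mathcal J_0$ does.

At a diagonal pair, the differential splits into one $2\times2$ block for each matrix position $(l,m)$. Put $a=\frac{\mathrm i}\pi(A_{ll}-A_{mm})$ and $b=\frac{\mathrm i}\pi(B_{ll}-B_{mm})$. Up to normalization, the block consists of the integrals of
$$\omega_0=z^{-a}(z-1)^{-b}\frac{dz}{z},\qquad \omega_1=z^{-a}(z-1)^{-b}\frac{dz}{z-1}$$
over the loops around $0$ and $1$. Since $a\omega_0+b\omega_1$ is exact, its determinant reduces to Pochhammer's beta integral. It equals
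$$\frac{\text{const}\cdot e^{\ell(a,b)}}{\Gamma(1+a)\Gamma(1+b)\Gamma(1-a-b)}$$
with $\ell$ linear. Pairing $(l,m)$ with $(m,l)$ gives $\mathcal J=\text{const}\cdot\mathcal J_0$ on diagonal pairs.

Each irreducible component of $\{\mathcal J_0=0\}$ meets the diagonal pairs transversally at a point lying on no other component. Hence $\mathcal J$ and $\mathcal J_0$ have the same divisor. Both are of exponential type, so their ratio is the exponential of an affine function. The ratio is conjugation invariant and constant on diagonal pairs, so it is constant.

The real map is therefore a local diffeomorphism with the stated Jacobian. It is proper by (a), and its target is simply connected. ∎

Fix $b=\sigma(\Psi)\in\mathcal B$. Call $z\ne0,1$ *regular* if $\Phi(z)$ has the maximal number of distinct eigenvalues. All but finitely many points are regular. The reduced characteristic polynomial annihilates $\Phi(z)$ for real $z$, hence for all $z$. So $\Phi$ is holomorphically diagonalizable near each regular point.

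On the spectral curve put
$$\theta=\operatorname{Re}\left(\tfrac{\mathrm i}\pi\, y\,dz\right).$$
This form vanishes along the real axis. Near a regular point, let $\theta_1,\dots,\theta_n$ be its branches, counted with multiplicity.

A *period* is an integral of $\theta$ along a path on the curve that lies over regular points of $\overline{\mathbb H}$ and has real endpoints. Let $\operatorname{Per}(b)$ be the group generated by the periods. It contains the integrals over closed loops. Using small semicircles around $0,1,\infty$, it also contains the eigenvalues of $A$, $B$ and $A+B$.

The next lemma is a variant of the local WKB theorem of [KNPS].

**Lemma 2.** *Let $\Psi_t\to\Psi$ be Hermitian pairs, indexed by a sequence $t\to\infty$, and let $g_t$ solve (1) for $t\Psi_t$. Near any regular $z_0\in\overline{\mathbb H}$ there are primitives $\phi_l$ of $\theta_l$ and bases $c_{1,t},\dots,c_{n,t}$ of $\mathbb C^n$ such that, uniformly in $z$ and $a\in\mathbb C^n$,*
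$$\Big|g_t(z)\sum_l a_lc_{l,t}\Big|=e^{o(t)}\max_l|a_l|e^{t\phi_l(z)}.$$

*Proof.* Diagonalize $\Phi$ near $z_0$. Solutions then satisfy $v'=t(\frac{\mathrm i}\pi Y+o(1))v$, where $Y$ has scalar diagonal blocks with distinct eigenvalues. Choose two nearby independent directions $e,e'$, and an order of the blocks, such that the values $\theta(e)$ decrease strictly from block to block, and likewise $\theta(e')$. Take a small parallelogram centred at $z_0$ with sides along $e,e'$, initial corner $z_-$ and final corner $z_+$.

Fix $\epsilon>0$. For large $t$, motion along $e$ or $e'$ preserves the cone $|v_{>k}|\le\epsilon|v_{\le k}|$, because the ratio of the two sides decreases on its boundary. Backward motion likewise preserves $|v_{<k}|\le\epsilon|v_{\ge k}|$.

Let $E_k$ be the space of solutions with $v_{>k}(z_-)=0$ and $v_{<k}(z_+)=0$. Its dimension is at least the size of block $k$. Throughout the parallelogram, its members make an angle $o(1)$ with block $k$. So $d\log|v|=t(\theta+o(1))$ for the corresponding branch $\theta$. The spaces $E_k$ are almost orthogonal, hence complementary. Take a basis of each that is orthonormal at $z_0$. ∎

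## 3. Matrices with a prescribed hive

We use the coordinates of Fock and Goncharov [FG]. Let $f=(f_p)_{p\in T_n}$ have nonzero entries, with $f_{n00}=1$. Define $g_1=I$, $g_2=\operatorname{diag}(x_1,\dots,x_n)$ and an upper triangular matrix $g_3=(c_{lm})$ by
$$f_{ijk}=x_{n-j+1}\cdots x_n\cdot m_{ik}.$$
Here $m_{ik}$ is the minor of $g_3$ in rows $1,\dots,k$ and columns $i+1,\dots,i+k$, and $m_{i0}=1$. We have
$$m_{ik}=m_{i,k-1}\,c_{k,i+k}+(\text{a polynomial in lexicographically earlier entries}).\tag{3}$$
So these equations determine the $g_r$, and the entries of $g_r^{\pm1}$ are Laurent polynomials in $f$ over $\mathbb Z$.

Let $\mathbf a_i,\mathbf b_j,\mathbf c_k$ be the rows of $g_1,g_2,g_3$, with those of $g_2$ in reverse order. Then $\det(\mathbf a_{\le i},\mathbf b_{\le j},\mathbf c_{\le k})=\pm f_{ijk}$. The next lemma is a form of results in [Ka, GS].

**Lemma 3.** *Over a non-archimedean valued field, suppose $|f_p|=e^{h_p}$ for a hive $h$. Then any determinant made of $i$ rows of $g_1$, $j$ rows of $g_2$ and $k$ rows of $g_3$ has absolute value at most $e^{h_{ijk}}$.*

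*Proof.* Let $\mathcal O$ be the valuation ring. For $q=(i,j,k)$ with sum $n+1$ and entries in $[0,n]$, the vectors $\mathbf a_{\le i},\mathbf b_{\le j},\mathbf c_{\le k}$ satisfy a unique linear relation up to scale. By Cramer's rule it has the form
$$f_{i-1,j,k}\,\mathbf a_q\pm f_{i,j-1,k}\,\mathbf b_q\pm f_{i,j,k-1}\,\mathbf c_q=0.\tag{4}$$
Here $\mathbf a_q\in\mathbf a_i+\operatorname{span}(\mathbf a_{<i})$, and similarly for $\mathbf b_q$ and $\mathbf c_q$. Terms with a negative index are omitted.

If $i+j+k=n$ and $i\ge2$, uniqueness gives
$$\mathbf a_{(i,j+1,k)}-\mathbf a_{(i,j,k+1)}=\tau\,\mathbf a_{(i-1,j+1,k+1)}$$
for a scalar $\tau$. Expand both sides by (4) in the independent vectors $\mathbf b_{\le j+1},\mathbf c_{\le k+1}$, and compare coefficients of $\mathbf b_{j+1}$. This gives
$$|\tau|=\left|\frac{f_{ijk}\,f_{i-2,j+1,k+1}}{f_{i-1,j+1,k}\,f_{i-1,j,k+1}}\right|\le1 .$$
Since $\mathbf a_{(i,n+1-i,0)}=\mathbf a_i$, induction on $i$ gives $\mathbf a_q\in\mathbf a_i+\sum_{l<i}\mathcal O\mathbf a_l$. The same holds for $\mathbf b_q$ and $\mathbf c_q$, because $\mathbf b_{(n+1-j,j,0)}=\mathbf b_j$ and $\mathbf c_{(0,n+1-k,k)}=\mathbf c_k$.

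Now fix $p=(i,j,k)\in T_n$. Multiplying the three matrices by scalars from an extension field adds an arbitrary linear function to $h$. By concavity we may therefore assume that $h$ is maximal at $p$. It suffices to show that all $3n$ rows lie in the $\mathcal O$-span $R$ of $\mathbf a_{\le i},\mathbf b_{\le j},\mathbf c_{\le k}$.

For $i\le m<n$, let $(m,j',k')$ maximize $h$ among the points of $T_n$ with first coordinate $m$, $j'\le j$ and $k'\le k$. By concavity along segments to $p$, the values of $h$ at $(m+1,j'-1,k')$ and $(m+1,j',k'-1)$ are at most $h_{mj'k'}$. So (4) gives $\mathbf a_{(m+1,j',k')}\in R$. By induction on $m$, we get $\mathbf a_{m+1}\in R$. The other rows are treated symmetrically. ∎

Let $\mathbb T$ be the torus of phases $\zeta=(\zeta_p)_{p\ne(n,0,0)}$. Let $u=(u_1,u_2,u_3)$ range over a fixed compact neighbourhood $\mathcal K$ of the identity, with $u_1,u_3$ lower unipotent and $u_2$ upper unipotent. For $t\ge1$ and any real $h$ with $h_{n00}=0$, put
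$$f_p=\zeta_pe^{th_p},\qquad k_r=u_r\,g_r(f)\,u_1^{-1}.$$
Let $\Psi_t(h,\zeta,u)$ be the Hermitian pair such that $t\Psi_t$ has $H_r=k_r^*k_r$. We omit $u$ when it is the identity. By Lemma 1, $\|\Psi_t\|\le C(1+|h|)$.

Give $\mathbb Q(f)$ the *Gauss absolute value*
$$\Big|\sum a_mf^m\Big|=\max_{a_m\ne0}e^{\langle m,h\rangle}.$$
If $h$ is a hive, Lemma 3 for this field bounds every monomial of every determinant of rows. The Cauchy–Binet formula then gives, uniformly,
$$\log D_p(t\Psi_t(h,\zeta,u))=2th_p+O(1).\tag{5}$$
Take $p$ on the boundary of $T_n$ and use Lemma 1(a). The three spectra of $t\Psi_t$ are then $t\lambda,t\mu,t\nu$ up to $O(1)$, where $(\lambda,\mu,\nu)$ is the type of $h$.

Fix a closed ball $Q$ in the interior of the cone of hives.

**Lemma 4.** *Let $h$ be a hive and $0<\rho<1$. Let $W\subset(h+\rho Q)\times\mathbb T\times\mathcal K$ be a compact set with at least half the total measure. For large $t$, the set $\Psi_t(W)$ has Lebesgue measure at least $c\rho^{2n^2}$, where $c>0$ is independent of $\rho$.*

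*Proof.* The map $(f,u)\mapsto(k_2,k_3)$ is injective, by uniqueness of Gauss decompositions. By the Jacobians of those decompositions and (3), the holomorphic Haar form pulls back to
$$\pm\prod_{l<m}\frac{x_m}{x_l}\cdot\prod_{k=1}^nc_{kk}^{-k}\,m_{n-k,k}\cdot du\wedge\bigwedge_p d\log f_p .$$
At a hive of type $(\lambda,\mu,\nu)$ we have
$$|x_{n+1-j}|=e^{t\lambda_j},\qquad|c_{kk}|=e^{t(\mu_k+\lambda_{n+1-k})},\qquad|m_{n-k,k}|=e^{t(\nu_1+\dots+\nu_k)}.$$
Put $s(\lambda)=\sum_{l<m}(\lambda_l-\lambda_m)$. Since $\sum\lambda_l+\sum\mu_l=\sum\nu_l$, the squared modulus of the coefficient is $e^{t(s(\lambda)+s(\mu)+s(\nu))}$.

On $h+\rho Q$ all gaps in the type are at least $c\rho$. So for large $t$,
$$\mathcal J_0(t\Psi_t)\le Ce^{t(s(\lambda)+s(\mu)+s(\nu))}(t\rho)^{-3n(n-1)/2}.$$
By Lemma 1(b), Haar measure divided by $\mathcal J_0$ pushes forward to a multiple of Lebesgue measure. There are $n(n+3)/2$ variables $f_p$. Hence $t\Psi_t(W)$ has measure at least
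$$c(t\rho)^{n(n+3)/2+3n(n-1)/2}=c(t\rho)^{2n^2}.$$
The space of Hermitian pairs has dimension $2n^2$, so the lemma follows. ∎

## 4. The spectral curve of a hive

Let $\Gamma_h\subset\mathbb R$ be the group generated by the entries of $h$.

**Proposition 5.** *For each hive $h$ there is $\beta(h)\in\mathcal B$ such that $\sigma(\Psi_t(h,\zeta,u))\to\beta(h)$ as $t\to\infty$, for every $u$ and every $\zeta$ whose coordinates are algebraically independent over $\mathbb Q$. Moreover,*
$$\operatorname{Per}(\beta(h))\subset\Gamma_h .$$

By §3, the three spectra determined by $\beta(h)$ then form the type of $h$.

We use the following standard facts about non-archimedean valued fields (see [vR]).

* Every such field $F$ has a spherically complete extension $F_0$ with the same value group.
* Over $F_0$, finite-dimensional normed spaces have orthogonal bases, and the Hahn–Banach theorem holds.
* Any two valued extensions of $F$ embed in a common one.

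Let $K$ be such a field, and let $\|\cdot\|$ be the maximum norm on $K^n$. A *harmonic family with curve $b\in\mathcal B$* is a family of norms $\|\cdot\|_z$ on $K^n$, indexed by the regular points of $\overline{\mathbb H}$, with two properties. First, the norms are uniformly equivalent to $\|\cdot\|$. Second, near each point there are a basis $e_l$, called a *frame*, and primitives $\phi_l$ of $\theta_l$ with
$$\Big\|\sum a_le_l\Big\|_z=\max_l|a_l|e^{\phi_l(z)} .$$
The family has *boundary values* $(g_1,g_2,g_3)$ if $\|v\|_z=\|g_rv\|$ on $I_r$. Using the same frames, it extends to any valued extension of $K$.

*Proof of Proposition 5.*

**Step 1: comparing frames.** Let $e_l=\sum_m s_{lm}e'_m$ relate two frames on the same open set. Then $|s_{lm}|\le e^{\phi_l-\phi'_m}$ and $|\det s|=e^{\sum\phi_l-\sum\phi_l'}$. Some term of the determinant has absolute value at least $|\det s|$. So for some permutation $\tau$,
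$$\phi_l-\phi'_{\tau(l)}\equiv\log|s_{l\tau(l)}|\in\log|K^\times|\quad\text{for all }l.\tag{6}$$
This argument also shows that the norms determine the curve.

**Step 2: a maximum principle.** Let $\|\cdot\|_z$ and $\|\cdot\|'_z$ be harmonic families, and let $T:K^n\to K^n$ be additive with $\|Tv\|\le C\|v\|$. *If $\|Tv\|'_z\le\|v\|_z$ for all $v$ when $z$ is real, then the same holds for all $z$.*

Indeed, in local frames,
$$\log\sup_v\frac{\|Tv\|'_z}{\|v\|_z}=\max_{l,m}\big(C_{lm}+\phi'_m(z)-\phi_l(z)\big)$$
with constants $C_{lm}\in[-\infty,\infty)$. This function is subharmonic and bounded above. It is continuous up to the boundary, outside a finite set. The classical maximum principle applies.

Taking $T=\mathrm{id}$, we see that the boundary values determine the family and its curve.

**Step 3: descent.** Suppose $K\supset F_0$ and the boundary values have entries in $F_0$. We claim that the frames can be chosen in $F_0^n$.

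Given a frame $e_l$, take an orthogonal basis $\alpha_j$ of the $F_0$-span of its entries. Extend the coordinate functionals to $F_0$-linear maps $\pi_j:K\to F_0$ with $|\alpha_j\pi_j(x)|\le|x|$. Let $T_j$ be $\alpha_j\pi_j$ applied entrywise. It commutes with each $g_r$, so by Step 2 it does not increase any $\|\cdot\|_z$.

Since $e_l=\sum_jT_je_l$, multilinearity gives indices $j(l)$ with
$$|\det(T_{j(l)}e_l)_l|\ge|\det(e_l)_l|.$$
For $z$ in the domain of the frame, the $K$-linear map $e_l\mapsto T_{j(l)}e_l$ does not increase $\|\cdot\|_z$, and its determinant has absolute value at least $1$. By Cramer's rule it is an isometry. So $(\pi_{j(l)}e_l)_l$ is a frame in $F_0^n$.

**Step 4: passing to the limit.** We use an ultralimit, as in [KNPS]. Take any sequence $t\to\infty$ along which $\Psi_t(h,\zeta,u)$ converges, say to $\Psi$, and a nonprincipal ultrafilter on it. For complex sequences with $|a_t|\le e^{O(t)}$, put $|a|=\lim|a_t|^{1/t}$. Modulo the sequences with $|a|=0$, they form a non-archimedean valued field $K$.

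Let $F=\mathbb Q(f)$ with the Gauss absolute value. Its logarithmic value group is $\Gamma_h$. By algebraic independence, $f_p\mapsto(\zeta_pe^{th_p})_t$ embeds $F$ isometrically in $K$.

Let $g_t$ solve (1) for $t\Psi_t$. By Lemmas 1(a) and 2, the norms
$$\|v\|_z=\lim|g_t(z)u_1v_t|^{1/t}$$
form a harmonic family with curve $\sigma(\Psi)$ and boundary values $g_r(f)$. Extend scalars to a field containing both $K$ and $F_0$, and apply Step 3. We get such a family over $F_0$. The field $F_0$ and the boundary values depend only on $h$. By Step 2, so does $\sigma(\Psi)$. This proves the convergence.

**Step 5: periods.** Follow a path on the curve from a real point, and let $S$ be the running integral of $\theta$. Work with frames over $F_0$. We claim that $\phi_l-S\in\Gamma_h$ for every frame vector belonging to the branch being followed.

At a real point, $\phi_l=\log\|g_re_l\|\in\Gamma_h$, so the claim holds at the start. It persists within a frame, and under a change of frame by (6). At a real endpoint we again have $\phi_l\in\Gamma_h$, so $S\in\Gamma_h$. ∎

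## 5. Hölder continuity

**Proposition 6.** *On bounded sets of hives, $|\beta(h)-\beta(h')|\le C|h-h'|^{1/4}$.*

For positive definite $P=g^*g$ and $R=k^*k$, let $\vec d(P,R)$ be the decreasing list of logarithms of the singular values of $kg^{-1}$. Then $d=|\vec d\,|$ is the invariant Riemannian distance, which has nonpositive curvature.

For a decreasing vector $v$, the function $\langle v,\vec d\,\rangle$ is a nonnegative combination of the $\log\|\wedge^j(kg^{-1})\|$ plus a multiple of $\log|\det kg^{-1}|$. So it satisfies the triangle inequality, and it is subharmonic when $g$ and $k$ vary holomorphically. The same holds for $d$, which is the supremum over decreasing unit vectors $v$.

We also need the inequality
$$\tfrac12\big[d(P_0,R_1)^2+d(P_1,R_0)^2-d(P_0,R_0)^2-d(P_1,R_1)^2\big]\le\langle\vec d(P_0,P_1),\vec d(R_0,R_1)\rangle.\tag{7}$$
To prove it, join the points by geodesics $P_a$ and $R_b$. The left side is the integral of $-\partial_a\partial_b\frac12d(P_a,R_b)^2$ over the unit square. At a given $(a,b)$, normalize so that $P=I$, $\dot P=2X$, $R=e^{2S}$ and $\dot R=2e^SYe^S$. The spectra of $X$ and $Y$ are the two vectors on the right of (7). The integrand is
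$$\operatorname{tr}(X\dot S)=\operatorname{tr}\Big(X\,\frac{\operatorname{ad}S}{\sinh\operatorname{ad}S}\,Y\Big).$$
The function $x/\sinh x$ is the Fourier transform of a probability density. So the operator applied to $Y$ is an average of unitary conjugations, and (7) follows from von Neumann's trace inequality.

*Proof of Proposition 6.* We may assume that $\rho=|h-h'|$ is small and positive. Put $\delta=(h'-h)/\rho$ and $\kappa(z)=|z|^{-1}+|z-1|^{-1}$. Let $\vec\theta(z,e)$ be the decreasing list of the values $\theta_l(e)$ at $z$ for the curve $\beta(h)$. Define $\vec\theta'$ likewise for $\beta(h')$.

**Step 1: two maps with the same boundary values.** On the strip $0\le\operatorname{Re}w\le1$, put $f(w)=\zeta e^{t(h+w\delta)}$. Let $\Psi_t(w)$ be the corresponding pair from §3, and let $H(z,w)=g(z)^*g(z)$ for the solution of (1) with $t\Psi_t(w)$. Seen from $w=\rho$, the line $\operatorname{Re}w=1$ has harmonic measure $\rho$.

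Averaging Proposition 5 over $\mathbb T$, we can choose $\zeta=\zeta_t$ so that

* $\sigma(\Psi_t(\rho))\to\beta(h')$, and
* $\sigma(\Psi_t(w))\to\beta(h)$ in harmonic measure on $\operatorname{Re}w=0$.

The first map is $H'(z)=H(z,\rho)$.

For the second, fix $z$. The Wiener–Masani theorem [WM] gives a bounded holomorphic matrix function $k_z(w)$ on the strip, with bounded inverse, such that $k_z^*k_z=H(z,\cdot)$ almost everywhere on the boundary. It is unique up to a constant unitary factor. Put $\tilde H(z)=k_z(\rho)^*k_z(\rho)$. For $z\in I_r$ we may take $k_z(w)=g_r(f(w))$. Hence $\tilde H=H'$ on the real axis.

The maps $H(\cdot,w)$ have speed at most $Ct\kappa$. By subharmonicity in $w$, so does $\tilde H$. Subharmonicity and Lemma 2 also give, for decreasing $v$ and a segment in $\mathbb H$ with unit direction $e$,
$$\limsup_{t\to\infty}\frac1t\langle v,\vec d(\tilde H(z),\tilde H(z+\epsilon e))\rangle\le\int_0^\epsilon\big(\langle v,\vec\theta(z+se,e)\rangle+C\rho|v|\kappa(z+se)\big)\,ds.\tag{8}$$
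Here, on $\operatorname{Re}w=0$, we cut the segment into pieces covered by Lemma 2 and use the speed bound near nonregular points. On $\operatorname{Re}w=1$ we use only the speed bound.

**Step 2: an energy inequality.** By Arzelà–Ascoli, along a subsequence the limit
$$G(z,z')=\lim\frac{d(H'(z),\tilde H(z'))^2}{2t^2}$$
exists locally uniformly, and $\sqrt G$ has gradient at most $C\kappa$ in each variable. We may also assume that $\Psi_t(\rho)$ converges. Below, $e$ runs over an arbitrary orthonormal basis of the plane, and $z$ is regular for $\beta(h')$.

By Lemma 2, $H'(z)$ is locally within $o(t)$ of the point $t(\phi'_1(z),\dots,\phi'_n(z))$ of an isometrically embedded flat $\mathbb R^n$. On a flat, $x\mapsto d(x,R)^2-|x|^2$ is convex, by nonpositive curvature. The $\phi'_l$ are harmonic. So, as distributions,
$$\Delta_zG\ge\sum_e|\vec\theta'(z,e)|^2 .$$
Applying (7) and (8) to difference quotients gives
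$$\partial_{z,e}\,\partial_{z',e}\,G\ge-\langle\vec\theta'(z,e),\vec\theta(z',e)\rangle-C\rho\,\kappa(z)\kappa(z').$$
Adding these gives a lower bound for $\sum_e(\partial_{z,e}+\partial_{z',e})\partial_{z,e}G$. Test it against $\chi(z)\eta(z-z')$, where $\chi\ge0$ is a cutoff and $\eta$ is an approximate identity. The operator $\partial_{z,e}+\partial_{z',e}$ annihilates $\eta(z-z')$. Integrating by parts once and letting $\eta$ concentrate, we obtain
$$\int_{\mathbb H}\chi\sum_e\langle\vec\theta',\vec\theta'-\vec\theta\rangle\le C\rho\int_{\mathbb H}\chi\kappa^2+C\int_{\mathbb H}|\nabla\chi|\,\kappa\sqrt{G(z,z)}.\tag{9}$$
The function $\sqrt{G(z,z)}$ is locally Lipschitz and vanishes on the real axis. Cutting off within $\epsilon$ of the real axis, or of a nonregular point, therefore costs $O(\epsilon)$. So (9) holds for every smooth $\chi\ge0$ on $\overline{\mathbb H}$ that vanishes near $0,1,\infty$.

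**Step 3: the poles.** Choose $\chi$ to rise from $0$ to $1$ between distances $\rho$ and $2\rho$ from each pole, using the coordinate $1/z$ at infinity. Then $\int\chi\kappa^2\le C\log(1/\rho)$ and $\int|\nabla\chi|\kappa\le C$.

Consider a semicircle around $0$ with radius in $[\rho,2\rho]$. Both maps send its endpoints to the same two points $H_1,H_2$, at distance $t|\lambda'|+O(1)$. Here $\lambda'$ is the first part of the type of $h'$.

Let $z$ lie a fraction $s$ of the way along the semicircle. Since $\Phi=A/z+O(1)$, the point $H'(z)$ is within $t(s|\lambda'|+C\rho)+O(1)$ of $H_1$, and within $t((1-s)|\lambda'|+C\rho)+O(1)$ of $H_2$. By subharmonicity in $w$, the same holds for $\tilde H(z)$. By comparison with a Euclidean triangle, for large $t$ both points are within $Ct\sqrt\rho$ of the same point of the geodesic $H_1H_2$.

The other two poles are treated in the same way. Thus $G(z,z)\le C\rho$ on the support of $\nabla\chi$, and the right side of (9) is at most $C\sqrt\rho$.

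**Step 4: conclusion.** Exchange $h$ and $h'$ and add the two inequalities. On a fixed disc in $\mathbb H$, for every unit vector $e$,
$$\int|\vec\theta'(z,e)-\vec\theta(z,e)|^2\le C\sqrt\rho .$$
As a function of $e$ on the unit circle, $\sum_l\theta_l(e)^k$ has $k$-th Fourier coefficient $(\mathrm i/2\pi)^k\operatorname{tr}\Phi(z)^k$. So for $k\le n$, the functions $\operatorname{tr}\Phi^k$ of the two curves differ by $O(\rho^{1/4})$ in $L^2$ of the disc. They lie in a fixed finite-dimensional space of rational functions, and $\sigma$ is a polynomial in their coefficients. ∎

## 6. Injectivity

**Proposition 7.** *If $\Psi$ is Hermitian and $\sigma(\Psi)=\beta(h)$, then $\mathbf h(\Psi)=h$. In particular, $\beta$ is injective.*

We use Brudnyi's Remez inequality [Br], combined with the two-constants theorem, in the following form. Let $U$ be plurisubharmonic on $\mathbb C^m$. Let $M(r)$ be its maximum on the complex ball of radius $r$ about a real point, and let $E$ be a subset of positive measure of the corresponding real ball. Then
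$$M(r)-\sup_EU\le C_m\Big(1+\log^+\frac{r^m}{|E|}\Big)\big(M(4r)-M(r)\big).\tag{10}$$

*Proof.* Identify complex pairs with $\mathbb C^m$ and Hermitian pairs with $\mathbb R^m$, where $m=2n^2$. Fix $p\in T_n$ and put
$$U_t(\Psi)=\frac1{2t}\log|D_p(t\Psi)|.$$
These functions are plurisubharmonic and locally uniformly bounded above, and $U_t(0)\to0$. So every sequence $t\to\infty$ has a subsequence along which $U_t$ converges in $L^1_{\rm loc}$ to a plurisubharmonic function $U$. Fix such a subsequence. By Hartogs' lemma, $\limsup\max_XU_t\le\max_XU$ for every compact set $X$.

**Step 1: $U$ is a function of $\sigma$.** Fix a complex pair, and cut the two monodromy loops into short arcs. On each arc choose a norm in which $\|\Phi(z)\|$ exceeds the spectral radius by less than $1$. The same norms work for nearby pairs, and changing norms costs factors independent of $t$. By Gronwall's inequality, $U\le C(1+|\sigma|)$.

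Over a nonempty Zariski open set, the complex map $\sigma$ is a surjective submersion with connected fibres. Indeed, the determinantal representations of a smooth plane curve, up to conjugacy, form the complement of the theta divisor in its Jacobian [Be].

A plurisubharmonic function that is bounded above on a connected smooth algebraic variety is constant. So over this open set $U=V\circ\sigma$, with $V$ plurisubharmonic. By the upper bound, $V$ extends plurisubharmonically across the complement. The plurisubharmonic functions $U$ and $V\circ\sigma$ agree almost everywhere, hence everywhere.

**Step 2: its value.** Let $Y$ be the compact set of Hermitian pairs with $\sigma=\beta(h)$, and let $U_0$ be the value of $U$ on $Y$. By (5), Proposition 5 and Hartogs' lemma, $U_0\ge h_p$.

For the reverse inequality, take $r$ small and $\rho=r^L$, with $L$ a large constant. By Egorov's theorem, we may choose $W$ in Lemma 4 so that the convergence in Proposition 5 is uniform on $W$. For large $t$, Proposition 6 and (5) give
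$$|\sigma-\beta(h)|\le C\rho^{1/4}\quad\text{and}\quad U_t\le h_p+r\qquad\text{on }\Psi_t(W).$$
By the Łojasiewicz inequality, $\Psi_t(W)$ lies within $r/2$ of $Y$ if $L$ is large enough. Cover this neighbourhood by $O(r^{-m})$ balls of radius $r$ centred on $Y$. By Lemma 4, one of them contains a set $E$ with $|E|\ge cr^{m+mL}$ on which $U_t\le h_p+r$.

Let $M_t(s)$ be the maximum of $U_t$ on the concentric complex ball of radius $s$. For large $t$, the mean value inequality gives $M_t(r)\ge U_0-r$. Hartogs' lemma and upper semicontinuity of $U$ along $Y$ give $M_t(\sqrt r)\le U_0+\epsilon(r)$, where $\epsilon(r)\to0$ as $r\to 0$. Since $M_t(s)$ is convex in $\log s$,
$$M_t(4r)-M_t(r)\le\frac{C(\epsilon(r)+r)}{\log(1/r)} .$$
Now (10) gives $U_0-h_p-2r\le C'(\epsilon(r)+r)$. Letting $r\to0$, we get $U_0=h_p$.

**Step 3: formula (2).** Let $\Psi\in Y$. Since the original sequence was arbitrary, Hartogs' lemma gives $\mathbf h_p(\Psi)\le h_p$.

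Conversely, apply (10) to $U_t$, with $E$ the whole real ball of radius $r$ about $\Psi$. As $t\to\infty$ and then $r\to0$, both $M_t(r)$ and $M_t(4r)$ approach $U(\Psi)=h_p$. Hence $\mathbf h_p(\Psi)\ge h_p$. ∎

## 7. Actions and periods

The Gaudin Hamiltonians $\operatorname{tr}\Phi(w)^k$, with $w$ real and outside any given finite set, generate the same algebra as the components of $\sigma$. For a real polynomial $Q$ with derivative $q$, the Hamiltonian $\operatorname{tr}Q(\Phi(w))$ generates
$$\dot\Phi(z)=\Big[\frac{\mathrm i\,q(\Phi(w))}{w-z},\ \Phi(z)\Big].$$
This flow preserves $\sigma$ and $A+B$.

A loop $X(s)=k(s)X(0)k(s)^{-1}$ in an orbit, with $0\le s\le 1$ and $k(0)=I$, bounds a disc. Close up the path $k$ inside the stabilizer and apply Stokes' theorem. Up to a universal sign, the symplectic area of the disc is
$$\mathcal A(X)=\int_0^1\operatorname{tr}\big(X\,\mathrm i^{-1}\dot kk^{-1}\big)\,ds-\sum_\alpha\alpha\,\arg\det\big(k(1)|_{\ker(X(0)-\alpha)}\big).\tag{11}$$
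This holds modulo $2\pi$ times the group generated by the eigenvalues $\alpha$.

**Lemma 8.** *Let $(A(s),B(s))$ be a loop of Hermitian pairs with curve $b$ and $\dot\Phi=[Z,\Phi]$, where*
$$Z(z,s)=Z_\infty(s)+\sum_a\frac{\mathrm i\,q_a(\Phi(w_a))}{w_a-z}.$$
*Here $Z_\infty$ is skew-Hermitian, the $q_a$ are real polynomials, and the $w_a$ are distinct regular real points. Then*
$$\mathcal A(A)+\mathcal A(B)-\mathcal A(A+B)\in2\pi\operatorname{Per}(b).$$

*Proof.* Solve $\dot k=Zk$ with $k(z,0)=I$. Then $k(z,1)$ is holomorphic away from the $w_a$, is unitary for real $z$, and commutes with $\Phi(z)$ at $s=0$.

Let $\Sigma$ be the compact normalization of the reduced spectral curve. All eigenvalues of $\Phi(z)$ are real for real $z$, so $\Sigma$ is unramified over $\mathbb{RP}^1$. It is the double of its part $\Sigma^+$ over $\overline{\mathbb H}$. Put
$$\chi(z,y)=\det\big(k(z,1)|_{\ker(\Phi(z)-y)}\big).$$
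This is a product of eigenvalues of $k(z,1)$. So it extends holomorphically, without zeros, to $\Sigma$ minus the points over the $w_a$. It has modulus one on $\partial\Sigma^+$.

Near $w_a$, the matrix $Z$ is $\mathrm iq_a(\Phi(z))/(w_a-z)$ plus a holomorphic term. So $k(z,1)$ is a holomorphic invertible matrix times $\exp(\mathrm iq_a(\Phi(z))/(w_a-z))$. Thus $\log\chi$ has at most simple poles over $w_a$, and the residues of $(\log\chi)\,y\,dz$ there sum to $-\mathrm i\operatorname{tr}(\Phi\, q_a(\Phi))(w_a)$.

Over $0$, the residues sum to $\mathrm i\sum_\alpha\alpha\arg\det(k(0,1)|_{\ker(A-\alpha)})$. The same holds over $1$ with $B$, and over $\infty$ with $A+B$ and the opposite sign. Also,
$$\mathrm i^{-1}\operatorname{tr}\big(AZ(0)+BZ(1)-(A+B)Z(\infty)\big)=\sum_a\operatorname{tr}(\Phi\, q_a(\Phi))(w_a).$$
By (11), the sum of all the residues is $-\mathrm i\,(\mathcal A(A)+\mathcal A(B)-\mathcal A(A+B))$, modulo $2\pi\mathrm i\operatorname{Per}(b)$.

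The winding numbers of $\chi$ define a class in $H^1(\Sigma^+;\mathbb Z)\cong H_1(\Sigma^+,\partial\Sigma^+;\mathbb Z)$. Represent it by a system $\gamma$ of disjoint arcs and loops over regular points other than the $w_a$. Then $\log\chi$ has a branch on $\Sigma^+\setminus\gamma$ that jumps by $2\pi\mathrm i$ across $\gamma$. Extend it by $\log\chi(\bar x)=-\overline{\log\chi(x)}$. By the residue theorem on the cut surface, the sum of the residues is
$$\pm\Big(\int_\gamma-\int_{\bar\gamma}\Big)y\,dz=\mp2\pi\mathrm i\int_\gamma\theta\ \in\ 2\pi\mathrm i\operatorname{Per}(b).\qquad∎$$

Call an analytic submanifold contained in $\mathcal B$ *equisingular* if, along it, the reduced characteristic polynomial has constant degree and varies analytically, and the nonregular points move analytically without colliding. Every semialgebraic family of curves has a finite stratification into such pieces. On a small ball in such a piece, all periods continue to analytic functions, of which there are countably many.

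**Lemma 9.** *On an equisingular manifold, the differentials of the periods span each cotangent space.*

*Proof.* Let a tangent vector, denoted by a dot, annihilate all periods. Near a nonregular point $z_j$, each root $y$ is an analytic function of the parameters and of a local coordinate $\xi=(z-z_j)^{1/k}$ on $\Sigma$. So at fixed $z$ we have $\dot y=O(\xi^{1-k})$, and $\dot y\,dz$ is holomorphic there. It is also holomorphic over $0,1,\infty$, because the residues of $y\,dz$ are periods.

By assumption, $\dot\theta$ has a single-valued primitive on $\Sigma^+$ that vanishes on the boundary. This primitive is harmonic, hence zero. So $\dot y=0$. ∎

## 8. Proofs of the theorems

Write $M,M^\circ,P$ for $M_{\boldsymbol\lambda},M^\circ_{\boldsymbol\lambda},P_{\boldsymbol\lambda}$, and $\operatorname{Liou}$ for Liouville measure. Apply $\sigma$ and $\beta$ triangle by triangle. For $h\in P$, let $\Gamma_h$ be generated by the entries of all its hives.

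Triangles with matching spectra can be conjugated to fit together. So $\beta:P\to\sigma(M)$ is a continuous injection.

A Gaudin Hamiltonian of one triangle acts on the earlier triangles by conjugation and fixes the later ones. So all components of $\sigma$ Poisson commute. The image under $\sigma$ of a stratum of dimension $2d'$ is therefore a semialgebraic set of dimension at most $d'$. In particular, $\dim P\le d$.

**Step 1: total volume.** We claim that
$$\dim P=d\qquad\text{and}\qquad\operatorname{Liou}(M^\circ)\le(2\pi)^d\operatorname{vol}(P).\tag{12}$$

For rational $\boldsymbol\lambda$ this is standard, with equality. The space $M$ is a projective GIT quotient of complex dimension $d$, and a multiple of the reduced form is the curvature of a continuous metric on its ample line bundle [Sj]. So for sufficiently divisible $m\to\infty$,
$$\dim(V_{m\lambda^1}\otimes\dots\otimes V_{m\lambda^N})^{U(n)}\sim (m/2\pi)^d\operatorname{Liou}(M^\circ).$$
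The left side is the number of lattice points in $mP$.

In general, let $\mathcal L$ be the smallest rational linear subspace containing $\boldsymbol\lambda$, and consider $\boldsymbol\lambda'\in\mathcal L$ near $\boldsymbol\lambda$. The polytopes are the fibres of a rational linear projection of a rational cone. So $P_{\boldsymbol\lambda'}$ has the same normal fan as $P$, and its volume is continuous in $\boldsymbol\lambda'$. The product of orbits is a fixed manifold $\mathcal F$, whose symplectic form and momentum map depend linearly on $\boldsymbol\lambda'$.

Let $H$ be the stabilizer of a point over $M^\circ$. It is the unitary group of a $*$-algebra. Let $\mathcal F_H$ be the manifold of points with stabilizer exactly $H$, keeping only the components that meet the zero level for $\boldsymbol\lambda$.

On $\mathcal F_H$, the $\mathfrak h$-component of the momentum map is determined by its traces against the central projections of that algebra. On each component these traces are fixed integer linear forms in $\boldsymbol\lambda'$. They vanish at $\boldsymbol\lambda$, hence on $\mathcal L$. So the momentum map is a submersion from $\mathcal F_H$ to $(\mathfrak h^\perp)^H$.

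Consequently, every relatively compact open subset of $M^\circ$ deforms, with its symplectic form, to an open subset of a $2d$-dimensional stratum of $M_{\boldsymbol\lambda'}$. Taking $\boldsymbol\lambda'$ rational gives $d\le\dim P$. So equality holds, and that stratum is $M^\circ_{\boldsymbol\lambda'}$. Letting rational $\boldsymbol\lambda'$ tend to $\boldsymbol\lambda$ proves (12).

**Step 2: the exceptional set is null.** Stratify $\sigma(M)$ into finitely many semialgebraic analytic manifolds that are equisingular for every triangle. The images of $M\setminus M^\circ$ and of the locus $\operatorname{rank}d\sigma<d$ have dimension less than $d$. We arrange that they lie in strata of dimension less than $d$. Let $B^\circ$ be the union of the $d$-dimensional strata. It is open in $\sigma(M)$.

By Lemma 9, a stratum of dimension less than $d$ is covered by countably many balls $V$, each embedded by a finite list $\Pi$ of periods. By Proposition 5, $\beta^{-1}(V)$ is a countable union of Borel sets $E$, on each of which $\Pi\circ\beta$ equals a linear map $L$ with integer coefficients.

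The map $L$ is injective on $E$. If $E$ had positive measure, Fubini's theorem would make $L$ injective on the affine span of $P$. Then $L(E)\subset\Pi(V)$ would have Hausdorff dimension $d$, which is impossible. So $\beta^{-1}(B^\circ)$ has full measure in $P$.

**Step 3: $\beta$ does not decrease volume.** Over $B^\circ$, the map $\sigma$ is a proper Lagrangian submersion. By the Liouville–Arnold theorem, the preimage of a small ball $V\subset B^\circ$ is a finite union of products of $V$ with a $d$-torus. Each has action coordinates $I=(I_1,\dots,I_d)$ that embed $V$.

We may take $2\pi I_j$ to be the area of a disc in $\mathcal F$ bounded by a closed lift of a closed trajectory. That trajectory is generated by a linear combination of Gaudin Hamiltonians of the triangles. Along the lift, each triangle moves as in Lemma 8. The area is
$$\sum_{r=1}^N\mathcal A(A_r)=\sum_{r=2}^{N-1}\big(\mathcal A(S_{r-1})+\mathcal A(A_r)-\mathcal A(S_r)\big),$$
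modulo $2\pi$ times integer combinations of eigenvalues. By Lemma 8 and Proposition 5,
$$I_j(\beta(h))\in\sum_r\operatorname{Per}(\beta(h^r))\subset\Gamma_h\qquad\text{for all }h\in\beta^{-1}(V).$$

So $\beta^{-1}(V)$ is a countable union of relatively closed sets $E$ with two properties. On $\beta(E)$, each $I_j$ is a fixed integer combination of periods. On $E$, the map $I\circ\beta$ equals a fixed linear map $L$ with integer coefficients.

If $E$ has positive measure, then as in Step 2, $L$ maps $\Lambda$ injectively to $\mathbb Z^d$. So $L$ multiplies volume by the positive integer $[\mathbb Z^d:L\Lambda]$. Together with Step 2, this gives
$$\operatorname{Liou}\big(\sigma^{-1}(\beta(X))\big)\ge(2\pi)^d\operatorname{vol}(X)\qquad\text{for every Borel set }X\subset P.\tag{13}$$

**Step 4: conclusion.** By (12), equality holds in (13) for every $X$, and the closed set $\sigma^{-1}(\beta(P))$ has full measure. It is therefore all of $M$. So $\beta:P\to\sigma(M)$ is a homeomorphism.

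Take $N=3$ and let $\boldsymbol\lambda$ vary. Then $\beta$ is a continuous bijection from the cone of hives onto $\mathcal B$. It is proper, because the curve bounds the type and the type bounds the hive. So it is a homeomorphism, and $\mathbf h=\beta^{-1}\circ\sigma$ by Proposition 7. This proves Theorem A.

For general $N$ we get $\mathbf H=\beta^{-1}\circ\sigma$. This gives parts 1 and 2 of Theorem B.

Equality in (13) also forces each fibre over $B^\circ$ to be a single torus, and forces $L\Lambda=\mathbb Z^d$ whenever $E$ has positive measure. Let $P'$ be the union of the interiors of the sets $E$ of Step 3, taken in the affine span of $P$. It is dense in $P$ by Baire's theorem. Its preimage is dense in $M$, because $\sigma^{-1}(B^\circ)$ has full measure and $\sigma$ is an open map on it.

Locally over $P'$ we have $I=L\circ\mathbf H$ with $L\Lambda=\mathbb Z^d$. So the coordinates of $\mathbf H$ in a fixed basis of $\Lambda$ differ from $I$ by an element of $GL_d(\mathbb Z)$ and a translation. They are therefore action coordinates on all of $\mathbf H^{-1}(P')$, and their flows define a free torus action that is transitive on the fibres. Each entry of $\mathbf H$ is locally a constant plus an integer combination of the $I_j$, hence of periods. This proves parts 3 and 4. ∎

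## References

[ANXZ] A. Alekseev, A. Neitzke, X. Xu, Y. Zhou, *WKB asymptotics of Stokes matrices, spectral curves and rhombus inequalities*, arXiv:2403.17906.

[APS] A. Alekseev, M. Podkopaeva, A. Szenes, *A symplectic proof of the Horn inequalities*, Adv. Math. 318 (2017).

[Be] A. Beauville, *Jacobiennes des courbes spectrales et systèmes hamiltoniens complètement intégrables*, Acta Math. 164 (1990).

[Bo] P. Boalch, *Stokes matrices, Poisson Lie groups and Frobenius manifolds*, Invent. Math. 146 (2001).

[Br] A. Brudnyi, *Local inequalities for plurisubharmonic functions*, Ann. of Math. 149 (1999).

[DK] V. Danilov, G. Koshevoy, *Discrete convexity and Hermitian matrices*, Trudy Mat. Inst. Steklova 241 (2003).

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[FM] H. Flaschka, J. Millson, *Bending flows for sums of rank one matrices*, arXiv:math/0108191.

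[GS] A. Goncharov, L. Shen, *Geometry of canonical bases and mirror symmetry*, Invent. Math. 202 (2015).

[HJRSW] J. Hurtubise, L. Jeffrey, S. Rayan, P. Selick, J. Weitsman, *Spectral curves for the triple reduced product of coadjoint orbits for SU(3)*, arXiv:1708.00752.

[HK] M. Harada, K. Kaveh, *Integrable systems, toric degenerations and Okounkov bodies*, Invent. Math. 202 (2015).

[HKKP] F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, *Towards categorical Kähler geometry*, arXiv:2609.00978.

[HL] B. Hoffman, J. Lane, *Stratified gradient Hamiltonian vector fields and collective integrable systems*, arXiv:2008.13656.

[Ka] J. Kamnitzer, *Hives and the fibres of the convolution morphism*, Selecta Math. 13 (2007).

[KNPS] L. Katzarkov, A. Noll, P. Pandit, C. Simpson, *Harmonic maps to buildings and singular perturbation theory*, Comm. Math. Phys. 336 (2015).

[KT1] A. Knutson, T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I*, J. Amer. Math. Soc. 12 (1999).

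[KT2] A. Knutson, T. Tao, *Honeycombs and sums of Hermitian matrices*, arXiv:math/0009048.

[Lo] J. Lombard, *Honey from the hives*, arXiv:1712.05460.

[Ma] C. Manon, *Toric degenerations and tropical geometry of branching algebras*, arXiv:1103.2484.

[MPW] A. Moitra, A. Postnikov, D. Woodruff, *Honeycombs and sums of Hermitian matrices, revisited*, arXiv:2607.06710.

[Sj] R. Sjamaar, *Holomorphic slices, symplectic reduction and multiplicities of representations*, Ann. of Math. 141 (1995).

[SL] R. Sjamaar, E. Lerman, *Stratified symplectic spaces and reduction*, Ann. of Math. 134 (1991).

[Sp] D. Speyer, *Horn's problem, Vinnikov curves, and the hive cone*, Duke Math. J. 127 (2005).

[vR] A. van Rooij, *Non-Archimedean Functional Analysis*, Dekker, 1978.

[We] J. Weitsman, *Integrable systems on $Fl_n\times Fl_n\times Fl_n/\!/SU(n)$ and $SU(n)$ tensor product multiplicities*, arXiv:1809.00748.

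[WM] N. Wiener, P. Masani, *The prediction theory of multivariate stochastic processes I*, Acta Math. 98 (1957).
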